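# Soft-edge expansions to all orders for the Gaussian and Laguerre β-ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dieng expressed the limit law of the k-th largest eigenvalue of the GOE and GSE through Painlevé II. We show that his formulas are the leading terms of complete asymptotic expansions in powers of $n^{-2/3}$. Each correction is a polynomial differential operator, independent of $k$, applied to the limit law. This proves a conjecture of Bornemann. The theorem holds for every $\beta>0$, for joint distributions, and for Wishart matrices uniformly in the aspect ratio.

## 1. Results

### 1.1 Setting

Fix $\beta>0$ and put
$$\kappa=\beta/2,\qquad \eta=1-1/\kappa,\qquad c=13-6(\kappa+\kappa^{-1})=1-6\kappa\eta^2 .$$
For real $p>n-1$, the Laguerre ensemble $(n,p)$ has density on $\lambda_1>\dots>\lambda_n>0$ proportional to
$$\prod_{i<j}(\lambda_i-\lambda_j)^\beta\prod_i\lambda_i^{\kappa(p-n+1)-1}e^{-\kappa\lambda_i}.$$
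With $n'=n+\eta/2$ and $p'=p+\eta/2$, set
$$\mu=(\sqrt{n'}+\sqrt{p'})^2,\quad \sigma=\frac{\mu^{2/3}}{(n'p')^{1/6}},\quad h=\frac14\Big(\frac1{\sqrt{n'}}+\frac1{\sqrt{p'}}\Big)^{4/3},\quad \tau=\frac{4\sqrt{n'p'}}{\mu}.$$
The value $p=\infty$ denotes the Gaussian ensemble, with weight $e^{-\kappa\lambda^2/2}$ and
$$\mu=2\sqrt{n'},\qquad\sigma=n'^{-1/6},\qquad h=n'^{-2/3}/4,\qquad\tau=0 .$$
In all cases $0\le\tau\le1$ and $h\asymp n^{-2/3}$, uniformly in $p$.

Let $x_i=(\lambda_i-\mu)/\sigma$ and $\mathcal N(s)=\#\{i:x_i>s\}$. For $f:\mathbb N_0^d\to\mathbb C$ with $|f(k)|\le C_f(1+|k|)^{C_f}$, define
$$F_n(s_1,\dots,s_d)=\mathbb E\,f(\mathcal N(s_1),\dots,\mathcal N(s_d)).$$
Let $F_\infty$ be the same expectation for the Airy$_\beta$ point process.

The choice $f(j)=\mathbf 1_{j<k}$ gives the distribution function of the $k$-th largest eigenvalue. The choice $f(j)=(1-\xi)^j$ gives the generating function studied by Dieng. Taking $d>1$ gives joint distribution functions and, after differentiation, joint densities and correlation functions.

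### 1.2 Previous results

Dieng [8] found the limiting generating function for $\beta=1,4$; see also [10]. Ramírez, Rider and Virág [20] established the limit for every $\beta$. For the largest eigenvalue and $\beta=1,2$, the rate $O(n^{-2/3})$ is due to El Karoui [9], Johnstone and Ma [16], and Ma [18].

Bornemann [4, 6] conjectured that for $\beta=1,2,4$ the generating function satisfies, for every $m$,
$$F_n(s)=F_\infty(s)+\sum_{j=1}^m h^j\sum_{k=1}^{2j}P_{\beta,j,k}(s,\tau)F_\infty^{(k)}(s)+O(h^{m+1}e^{-s}).\tag{1}$$
Here the $P_{\beta,j,k}$ are rational polynomials independent of $\xi$, and those for $\beta=1$ and $\beta=4$ agree after rescaling. The best results toward (1) that I know of are the following.

* For $\beta=2$, Bornemann [6] proved (1) for $m\le10$, using computer algebra. In the Laguerre case he assumes that $\tau$ stays away from $0$, and conjectures that this is unnecessary.
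* For $\beta=2$ and regular one-cut polynomial potentials, Liu, Mao and Zhang [17] proved that the law of the largest eigenvalue has an expansion to all orders. They obtain the derivative form for the first correction.
* For $\beta=1,4$, the derivation of (1) in [6] rests on unproved hypotheses. Expansions of the one-point density are proved in [5].
* For other $\beta$, there are results on the one-point density for even $\beta$ [13], and for $\beta=6$ [11].

### 1.3 New results

Let $\mathcal U$ be the enveloping algebra of the Lie algebra of polynomial vector fields. Its generators $e_0,e_1,\dots$ satisfy $[e_k,e_l]=(l-k)e_{k+l-1}$. It acts on functions of $d$ variables by
$$e_k=\sum_{j=1}^d s_j^k\,\partial_{s_j}.$$
Give $e_k$ the *weight* $k+2$.

**Theorem 1.** There are elements $D_1,D_2,\dots\in\mathcal U$, with coefficients in $\mathbb Q[\beta,\beta^{-1},\tau]$ and independent of $d$ and $f$, with the following properties. Each $D_j$ has no constant term and has weight at most $4j$, so its order is at most $2j$. For $m\ge0$ put
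$$R_m=F_n-F_\infty-\sum_{j=1}^mh^jD_jF_\infty .$$

**(a)** $F_\infty$ is smooth on the set where $s_1,\dots,s_d$ are distinct. On each compact subset of this set, $|\partial^\alpha R_m|\le Ch^{m+1}$ for every multi-index $\alpha$.

**(b)** If $d=1$, then for all $s_0\in\mathbb R$, $A>0$ and $\alpha\ge0$,
$$|\partial^\alpha R_m(s)|\le Ch^{m+1}e^{-As}\qquad(s\ge s_0).$$

**(c)** Written in the variables $\kappa^{1/3}s_j$ and the parameter $\kappa^{-1/3}h$, the series $D=1+\sum_jh^jD_j$ is invariant under $\beta\mapsto4/\beta$.

The bounds hold for all $n\ge n_0$ and all $p\in(n-1,\infty]$. The constants $C,n_0$ do not depend on $p$, and depend on $f$ only through $C_f$.

The function $(1-\xi)^j$ and each of its $\xi$-derivatives grow polynomially in $j$, uniformly for $|1-\xi|\le1$. Hence Theorem 1 proves (1), together with its differentiability in $s$ and $\xi$, the duality between $\beta=1$ and $\beta=4$, and the uniformity as $\tau\to0$.

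The $D_j$ are determined by the linear equations (5) below. The first two are
$$D_1=B_1e_2+B_2e_0^2,$$
$$D_2=\tfrac12B_1^2e_2^2+B_1B_2e_2e_0^2+\tfrac12B_2^2e_0^4+B_3e_3+B_4e_1e_0+B_5e_0,$$
where
$$B_1=\frac{1-2\tau}5,\qquad B_2=\frac{\tau-3}{5\beta},\qquad B_3=\frac{3\tau^2+2\tau-3}{35},$$
$$B_4=\frac{39-26\tau-4\tau^2}{175\kappa},\qquad B_5=\frac{(c-1)\tau^2-12cB_3}{24\kappa}-2B_4 .$$
For $d=1$ and $\beta=1,2$ they reproduce the entries with $j\le2$ in Tables 1 and 2 of [6].

For $\beta=1,4$, every term has a Painlevé representation. Let $0\le\xi\le1$, and let $q$ solve $q''=sq+2q^3$ with $q\sim\sqrt\xi\operatorname{Ai}(s)$ at $+\infty$. Put
$$F_\pm(s;\xi)=\exp\Big(-\frac12\int_s^\infty(x-s)q^2\,dx\mp\frac12\int_s^\infty q\,dx\Big).$$

**Corollary 2.** There are polynomials $\Pi_j$ with rational coefficients such that, with
$$G_\pm(s;\xi,h)=F_\pm(s;\xi)\Big(1+\sum_{j=1}^mh^j\,\Pi_j(s,\tau,\pm q,\pm q')\Big),$$
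the following hold up to $O(h^{m+1}e^{-As})$, uniformly in $s\ge s_0$, $\xi\in[0,1]$ and $p$:
$$\beta=1:\qquad \mathbb E(1-\xi)^{\mathcal N(s)}=\frac12\sum_\pm\Big(1\pm\sqrt{\tfrac{\xi}{2-\xi}}\Big)G_\pm(s;2\xi-\xi^2,h),$$
$$\beta=4:\qquad \mathbb E(1-\xi)^{\mathcal N(2^{-2/3}s)}=\frac12\sum_\pm G_\pm(s;\xi,2^{-2/3}h).$$

Dieng's main theorem is equivalent to the limit $n\to\infty$ of these two formulas.

### 1.4 Method and inputs

We compare an ensemble with the one in which $n$ or $p$ is lowered by one. A rank-one interpolation between them satisfies an exact Volterra equation (§3). Iterating it expands one step to all orders (§5). An algebraic identity (§6) then shows that $D^{-1}F_n$ is unchanged by the step, to all orders. Summing the steps identifies $D^{-1}F_n$ with $F_\infty$ (§7).

The proof of Theorem 1 uses the following results from [20, Theorems 1.3 and 1.4].

**(RRV)** For any sequence $p=p_n>n-1$ and any fixed $k$, the vector $(x_1,\dots,x_k)$ converges in law to the top $k$ points of the Airy$_\beta$ process. The points of this process tend to $-\infty$. The largest exceeds $s$ with probability $\exp(-(\frac23\beta+o(1))s^{3/2})$ as $s\to\infty$.

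The scaling in [20] uses $n,p$ in place of $n',p'$. Bounded changes of $n,p$ alter $\mu$ by $O(n^{-1/3}\sigma)$ and $\sigma$ by $O(\sigma/n)$, so they do not affect the limit.

Several ideas are borrowed:

* The rank-one construction goes back to Dixon and Anderson; see [12]. The strength of a spike is used as a variable in [3].
* The moment argument in Lemma 7 follows [7].
* Virasoro constraints for gap probabilities appear in [1].
* Section 2 constructs an irregular vector, in the spirit of [14, 15, 19].
* Lemma 11 is a form of the level-two null-vector calculation of [2].

From now until the end of §7, $p<\infty$ and $n$ is large. We write
$$\varepsilon=\sigma^2/\mu=2\sqrt h\asymp n^{-1/3},\qquad b=\sigma/\mu=\tau h,$$
and define
$$T(\lambda)=\kappa\,\frac{\lambda^2-2(n'+p')\lambda+(p-n)^2-\eta^2}{4\lambda^2},\tag{2}$$
$$Q(s)=\sigma^2T(\mu+\sigma s)=\frac{\kappa s(1+hs)+(c-1)b^2/24}{(1+bs)^2}.\tag{3}$$

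## 2. Construction of the operators

The Virasoro algebra of central charge $c$ has generators $L(v)$, linear in $v\in\mathbb R[s,s^{-1}]$, with
$$[L(v),L(w)]=L(vw'-v'w)-\frac c{12}\operatorname{Res}_0(v'''w).\tag{4}$$
Put $e_k=L(s^k)$ for $k\in\mathbb Z$. The central term vanishes on two nonnegative indices, and on two nonpositive indices.

Consider the module induced from a vector $1$ with $e_{-k}1=\kappa\delta_{k,2}1$ for $k\ge1$. By the Poincaré–Birkhoff–Witt theorem it is identified with $\mathcal U$, on which $e_0,e_1,\dots$ act by left multiplication.

Let $\mathcal U_r$ be the span of the monomials of weight at most $r$, with $\mathcal U_r=0$ for $r<0$. Put $X_k=e_{-k}-\kappa\delta_{k,2}$ for $k\ge1$. Then $[X_k,X_l]=(k-l)X_{k+l+1}$.

**Lemma 3.**

1. $X_k\,\mathcal U_r\subset\mathcal U_{r-k-1}$.
2. Only scalars are annihilated by all the $X_k$.
3. Suppose $w_k\in\mathcal U_{r-k-1}$ satisfy $X_kw_l-X_lw_k=(k-l)w_{k+l+1}$ for all $k,l\ge1$. Then some $w\in\mathcal U_r$ satisfies $X_kw=w_k$ for all $k$.

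*Proof.* For $m\ge0$,
$$X_ke_mw=e_mX_kw+(m+k)e_{m-k-1}w+\text{const}\cdot\delta_{m,k+2}\,w .$$
Induction on the length of a monomial gives (1). It also identifies the map induced by $X_k$ on the associated graded algebra, which is a polynomial ring in the symbols $\pi_m$ of the $e_m$. This map is the derivation
$$\bar X_k\pi_m=(m+k)\pi_{m-k-1},$$
where $\pi_{-2}=\kappa$ and the other $\pi$ with negative index are $0$. Indeed, the central term and the terms $X_{k+1-m}w$ have weight at least three below the leading weight.

On polynomials in $\pi_0,\dots,\pi_m$ we therefore have
$$\bar X_{m+1}=(2m+1)\kappa\,\partial/\partial\pi_m,\qquad \bar X_l=0\quad(l>m+1).$$
Applying this to the highest variable in a leading symbol proves (2).

For (3), let $\bar w_k$ be the symbol of $w_k$ in weight $r-k-1$, and take the largest $k$ with $\bar w_k\ne0$. The hypothesis gives $\bar X_l\bar w_k=0$ for $l>k$. Hence $\bar w_k$ involves only $\pi_0,\dots,\pi_{k-1}$. Integration in $\pi_{k-1}$ gives a symbol $\bar w$ of weight $r$ with $\bar X_k\bar w=\bar w_k$ and $\bar X_l\bar w=0$ for $l>k$.

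Lift $\bar w$ to $w\in\mathcal U_r$ and replace each $w_l$ by $w_l-X_lw$. This preserves the hypothesis and lowers the largest index. After finitely many steps all symbols vanish, and we conclude by induction on $r$. ∎

Put $v_k(s)=(1+bs)s^{-k}$ for $k\ge1$.

**Proposition 4.** There is a unique series $D=1+\sum_{j\ge1}h^jD_j$, with each $D_j\in\mathcal U$ free of constant term, such that
$$L(v_k)D=\operatorname{Res}_0(v_kQ)\,D\qquad(k\ge1).\tag{5}$$
The element $D_j$ lies in $\mathcal U_{4j}$ and has coefficients in $\mathbb Q[\kappa^{\pm1},\tau]$. Theorem 1(c) holds. Uniqueness among series with constant term $1$ persists if $h$ and $\tau$ are replaced by power series in $\varepsilon$ with $h=O(\varepsilon)$.

*Proof.* Let $\mathcal X_k=L(v_k)-\operatorname{Res}_0(v_kQ)=X_k+O(h)$. We have
$$v_kv_l'-v_k'v_l=(k-l)(1+bs)^2s^{-k-l-1}.$$
Its product with $Q$ has no residue, because $(1+bs)^2Q$ is quadratic and $k+l\ge3$ when $k\neq l$. Therefore
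$$[\mathcal X_k,\mathcal X_l]=(k-l)(\mathcal X_{k+l+1}+b\mathcal X_{k+l}).\tag{6}$$

The coefficient of $h^i$ in $\mathcal X_k$ raises weight by at most $4i-k-1$. For the term $\tau he_{1-k}$ this follows from Lemma 3(1). By (3), the scalar terms of positive order are multiples of $h^{k+1}$ and, for $k\ge3$, of $h^{k-2}$. They obey the same bound.

Suppose that $D_{<j}=1+\sum_{0<i<j}h^iD_i$ satisfies $\mathcal X_kD_{<j}=-h^jw_k+O(h^{j+1})$ for all $k$. Then $w_k\in\mathcal U_{4j-k-1}$, and (6) gives the hypothesis of Lemma 3(3). That lemma supplies $D_j$, whose constant term we discard. The construction divides only by integers and by $\kappa$.

For uniqueness, the first nonzero coefficient of the difference of two solutions would be annihilated by all $X_k$ and have no constant term. This contradicts Lemma 3(2).

Finally, put $\tilde s=\kappa^{1/3}s$ and $\tilde h=\kappa^{-1/3}h$. Relation (4) is invariant under this change of coordinate, and
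$$Q(s)\,ds^2=\frac{\tilde s(1+\tilde h\tilde s)+(c-1)\tau^2\tilde h^2/24}{(1+\tau\tilde h\tilde s)^2}\,d\tilde s^2 .$$
The module and the equations (5) now depend on $\beta$ only through $c$, which is invariant under $\beta\mapsto4/\beta$. ∎

## 3. An exact interpolation

We lower one parameter, called $N$, by one. The other parameter is called $M$. There are two cases.

* **Case I:** $N=n$, $M=p$. The lower ensemble is $(n-1,p)$.
* **Case II:** $N=p>n$, $M=n$. The lower ensemble is $(n,p-1)$.

A superscript "$-$" marks quantities of the lower ensemble.

Put $\lambda_0=0$. Independently of $\lambda$, let $(w_0,\dots,w_n)$ be Dirichlet with parameters $(\kappa(N-n),\kappa,\dots,\kappa)$; in Case I this means $w_0=0$. Define $\nu_j$ and $r_j$ by
$$\Big(\zeta\sum_{i=0}^n\frac{w_i}{\zeta-\lambda_i}\Big)^{-1}=\prod_{i=1}^n\frac{\zeta-\lambda_i}{\zeta-\nu_i}=1-\sum_{j=1}^n\frac{r_j}{\zeta-\nu_j}.\tag{7}$$
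Then $\lambda_1>\nu_1>\dots>\lambda_n>\nu_n\ge0$ and $r_j>0$. In Case I, $\nu_n=0$. The map $(\lambda,w)\mapsto(\nu,r)$ is a bijection. Expansion at infinity gives $\sum r_j=w\cdot\lambda$.

**Lemma 5.** The nonzero $\nu_j$ form the lower ensemble. The $r_j$ are independent of $\nu$ and of each other. They are gamma variables of rate $\kappa$ whose shapes sum to $\kappa M$.

*Proof.* Write $\Delta$ for the Vandermonde product. Partial fractions and Cauchy's determinant give the two Dixon–Anderson densities (see [12]), with normalizing constants independent of the nodes.

For Dirichlet weights with parameters $\alpha_i$ at nodes $\lambda_i$, the zeros $\nu$ of $\sum w_i/(\zeta-\lambda_i)$ have density proportional to
$$\Delta(\nu)\prod_{i<j}|\lambda_i-\lambda_j|^{1-\alpha_i-\alpha_j}\prod_{i,j}|\lambda_i-\nu_j|^{\alpha_i-1}.$$
For independent gamma variables $r_j$ of shapes $\alpha_j$ and rate $\kappa$, the zeros $\lambda$ of the right side of (7) have density proportional to
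$$\Delta(\lambda)\prod_{i<j}|\nu_i-\nu_j|^{1-\alpha_i-\alpha_j}\prod_{i,j}|\lambda_i-\nu_j|^{\alpha_j-1}\,e^{-\kappa\sum(\lambda_i-\nu_i)}.$$
In the second formula take all shapes equal to $\kappa$, except that in Case I the node $\nu_n=0$ has shape $\kappa(p-n+1)$.

Multiply the first density by that of the upper ensemble, and the second by that of the lower ensemble. Both products are proportional to
$$\Delta(\lambda)\Delta(\nu)\prod_{i,j}|\lambda_i-\nu_j|^{\kappa-1}e^{-\kappa\sum\lambda_i}\times\begin{cases}\prod\lambda_i^{\kappa(p-n+1)-1}&\text{in Case I},\\ \prod\nu_j^{\kappa(p-n)-1}&\text{in Case II},\end{cases}$$
where only nonzero points are included. ∎

For $t\ge0$, replace $r$ by $r/(1+t)$ in (7), keeping $\nu$ fixed. This defines $(\lambda(t),w(t))$. By Lemma 5, its law has density
$$(1+t)^{\kappa M}e^{-\kappa t\,w\cdot\lambda}\tag{8}$$
with respect to the law at $t=0$. Implicit differentiation of (7) at its zeros gives
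$$(1+t)\,\dot\lambda_i(t)=-w_i(t)\lambda_i(t).\tag{9}$$
In particular, $\lambda_i(t)$ decreases from $\lambda_i$ to $\nu_i$.

Let $F^t$ be the analogue of $F_n$ for $\lambda(t)$, with the scaling $\mu,\sigma$ of the upper ensemble. Put
$$g(t)=t^{\kappa N-1}(1+t)^{-\kappa M},\qquad (\mathcal G_xH)(t)=\kappa\sigma\int_0^t\frac{g(t')}{g(t)}e^{-\kappa(t-t')(\mu+\sigma x)}H(t')\,dt' .$$

**Proposition 6.** As distributions in $s$,
$$t(1+t)\,\partial_tF^t=\varepsilon^{-1}\sum_{j=1}^d(1+bs_j)\,\big(\mathcal G_{s_j}\partial_{s_j}F^{\bullet}\big)(t).\tag{10}$$

*Proof.* For a test function $\varphi$, let $G(\lambda)=\int\varphi(s)f(\mathcal N(s_1),\dots,\mathcal N(s_d))\,ds$. The function $f(\mathcal N(s_1),\dots,\mathcal N(s_d))$ is a finite linear combination of products $\prod_j\mathbf 1(s_j<x_{k_j})$, with $x_0=\infty$. Hence $G$ is smooth in the ordered eigenvalues. Moreover, applying $\sum_iv(x_i)\partial_{x_i}$ to $G$ amounts to applying $-\sum_jv(s_j)\partial_{s_j}$ to this function of $s$.

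Biasing the Dirichlet law by $w_i$ raises its $i$-th parameter by one. The biased vector has the law of $\chi w+(1-\chi)\mathbf e_i$, where $\mathbf e_i$ is the $i$-th unit vector and $\chi\sim\mathrm{Beta}(\kappa N,1)$ is independent of $w$. Since $\mathbb Ew_i=1/N$ for $i\ge1$, the substitution $t'=t\chi$ gives
$$\mathbb E_w\big[w_ie^{-\kappa t\,w\cdot\lambda}\big]=\kappa t^{-\kappa N}\int_0^t t'^{\,\kappa N-1}e^{-\kappa(t-t')\lambda_i}\,\mathbb E_w\big[e^{-\kappa t'w\cdot\lambda}\big]\,dt'.$$
Differentiate $\mathbb EG(\lambda(t))$ using (9), and then apply (8) and this identity. The result is
$$-t(1+t)\,\partial_t\mathbb EG(\lambda(t))=\kappa\int_0^t\frac{g(t')}{g(t)}\,\mathbb E\Big[\Big(\sum_i\lambda_ie^{-\kappa(t-t')\lambda_i}\partial_{\lambda_i}G\Big)(\lambda(t'))\Big]dt'.$$
Since $\lambda\partial_\lambda=(\mu/\sigma)(1+bx)\partial_x$, this is (10). ∎

## 4. A priori bounds

All constants in this section are uniform in $n\ge n_0$ and $p>n-1$.

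Write the density of $(x_i)$ as $\text{const}\cdot\Delta(x)^{2\kappa}\prod e^{-\kappa V(x_i)}$, where
$$V'(x)=\sigma-\frac{(p-n+\eta)b}{1+bx}.$$
Since $\mu b^2=\varepsilon$, each derivative $V^{(k)}$ with $k\ge2$ is uniformly bounded on any half-plane $\operatorname{Re}\zeta\ge s_0$. Put
$$Y(\zeta)=\sum_i\frac1{\zeta-x_i}-\frac12V'(\zeta).$$
For $\zeta=x+\mathrm i$ with $x\ge s_0$, taking imaginary parts gives
$$\sum_i|\zeta-x_i|^{-2}\le|Y(\zeta)|+C.\tag{11}$$
In particular, the number of points within a bounded distance of $x$ is $O(1+|Y(\zeta)|)$.

**Lemma 7.** For all $k\ge1$, $A>0$ and $x\ge s_0$,
$$\|Y(x+\mathrm i)\|_{L^k}\le C(1+|x|),\qquad \|\mathcal N(x)\|_{L^k}\le Ce^{-Ax}.$$

*Proof.* Let $\zeta=x+\mathrm i$ and $v(s)=(\zeta-s)^{-1}-b/(1+b\zeta)$. This function is bounded by $2$ on the real line and vanishes at the hard edge $s=-1/b$. Integration by parts gives the loop equation
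$$\mathbb E\big[(\kappa Y^2+\kappa\eta Y'-Q)(\zeta)\,H\big]=-\mathbb E\sum_iv(x_i)\,\partial_{x_i}H .$$
Take $H=Y^{k-2}\overline Y^{\,k}$ with an integer $k\ge2$. By (11), both $|Y'|$ and $\sum_i|\partial_{x_i}Y|$ are at most $|Y|+C$. Also $|Q(\zeta)|\le C(1+|x|)^2$. By Hölder's inequality, the finite number $Z=\|Y\|_{L^{2k}}$ satisfies
$$Z^{2k}\le C\big(Z^{2k-1}+(1+|x|)^2Z^{2k-2}+Z^{2k-3}\big).$$
This proves the first bound.

Next choose an integer $l\ge1/\kappa$. By Lemma 5, the largest point of $(n,p)$ is stochastically dominated by that of $(n,p+l)$. The latter ensemble has a log-concave density on the ordered chamber. By Prékopa's theorem, the survival function $\Sigma$ of its largest point is log-concave. We express $\Sigma$ in the scaling of $(n,p)$.

By (RRV), there are $R>0$ and $n_0$ such that $\Sigma(R)\le e^{-AR}\Sigma(0)$ for all $n\ge n_0$ and all $p$. Log-concavity then gives $\Sigma(x)\le e^{-Ax}$ for $x\ge R$. Thus $\mathbb P(x_1>x)\le Ce^{-Ax}$ for every $A$. Finally, (11) gives
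$$\mathcal N(x)\le C\sum_{j\ge0}\mathbf 1(x_1>x+j)\,\big(1+|Y(x+j+\mathrm i)|\big),$$
and Hölder's inequality proves the second bound. ∎

**Lemma 8.** On compact sets of distinct $s_j$, the function $F_n$ and each of its derivatives are uniformly bounded. If $d=1$, then $\partial^\alpha(F_n-f(0))=O(e^{-As})$ on $s\ge s_0$, for every $A$ and $\alpha$. The same bounds hold for $F_\infty$, and $F_n\to F_\infty$ pointwise.

*Proof.* Let the $s_j$ lie in $[x-R,x+R]$ and be separated by a fixed distance. Choose translates $\phi_j$ of a fixed bump function, equal to $1$ near $s_j$, with disjoint supports in $I_1=[x-R-1,x+R+1]$. For small $\delta\in\mathbb R^d$, the map $\Theta_\delta=\mathrm{id}+\sum\delta_j\phi_j$ is a diffeomorphism taking $s_j$ to $s_j+\delta_j$.

Let $I=[x-R-2,x+R+2]$. Changing variables gives
$$F_n(s+\delta)=\mathbb E\big[f(\mathcal N(s_1),\dots,\mathcal N(s_d))\,e^{\Lambda_\delta}\big],$$
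where
$$\Lambda_\delta=\sum_{x_i\in I}\log\Theta_\delta'(x_i)+2\kappa\sum_{\substack{i<j\\x_i,x_j\in I}}\log\frac{\Theta_\delta(x_i)-\Theta_\delta(x_j)}{x_i-x_j}+2\kappa\sum_{x_i\in I_1}\int_{x_i}^{\Theta_\delta(x_i)}Y_{\rm out}(y)\,dy,$$
$$Y_{\rm out}(y)=\sum_{x_j\notin I}\frac1{y-x_j}-\frac12V'(y).$$
Put $Z=1+|Y(x+\mathrm i)|$. By (11), $I$ contains $O(Z)$ points. Also by (11), the function $Y_{\rm out}-Y(x+\mathrm i)$ and each of its derivatives are $O(Z)$ on $I_1$. Hence each $\delta$-derivative of $\Lambda_\delta$ is $O(Z^2)$, and $\Lambda_0=0$. It follows that
$$|\partial^\alpha F_n(s)|\le C\,\mathbb E\big[|f(\mathcal N(s_1),\dots,\mathcal N(s_d))|\,Z^{2|\alpha|}\big].$$
Lemma 7 gives the first assertion. For $d=1$, take $x=s$ and $R=0$, and replace $f$ by $f-f(0)$.

In particular, the distribution function of each $x_k$ is locally Lipschitz, uniformly in $n$. So its limit has no atoms. Pointwise convergence follows from (RRV) and the uniform integrability given by Lemma 7. The derivative bounds pass to $F_\infty$ by the Arzelà–Ascoli theorem. ∎

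## 5. Expansion of one step

For test functions put $\|\varphi\|_r=\max_{|\alpha|\le r}\sup_s(1+|s|)^r|\partial^\alpha\varphi(s)|$. A family of distributions $X$ is $O_w(\varepsilon^K)$ if, for each $s_0$, there are $r,C,n_0$ such that
$$|\langle X,\varphi\rangle|\le C\varepsilon^K\|\varphi\|_r\qquad\text{for }\varphi\in C_c^\infty((s_0,\infty)^d),\ n\ge n_0,$$
uniformly in $p$ and $t$. Polynomial differential operators preserve this class. Lemma 7 and the monotonicity in (9) give $F^t=O_w(1)$.

Let $N'=N+\eta/2$, $M'=M+\eta/2$, $\theta=\sqrt{N'/\mu}$ and $\bar\theta=1-\theta$. Then
$$N'=\frac1{\varepsilon^3\bar\theta^2},\quad M'=\frac1{\varepsilon^3\theta^2},\quad\mu=\frac1{\varepsilon^3\theta^2\bar\theta^2},\quad\sigma=\frac1{\varepsilon\theta\bar\theta},\quad b=\varepsilon^2\theta\bar\theta,\quad\tau=4\theta\bar\theta.\tag{12}$$
Use the variable $u=t/(t+\theta)\in[0,1]$ and put $\omega=u(1-\bar\theta u)$, so that $t(1+t)\partial_t=\omega\partial_u$. Introduce the differential operators
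$$z=-\frac1\kappa\Big(\partial_t+\frac{g'}g\Big)=-\frac{\partial_t}\kappa-\frac{N-1/\kappa}t+\frac M{1+t},\qquad y=\frac{z-\mu}\sigma.\tag{13}$$
We have
$$\mu+\frac{N'}t-\frac{M'}{1+t}=\frac{\mu(t+\theta)^2}{t(1+t)}=\frac{\mu\theta}\omega ,$$
and therefore
$$y=-(\varepsilon^2\bar\theta\omega)^{-1}(1+\varepsilon^3\bar\theta^2\mathcal K),\tag{14}$$
$$\mathcal K=(1-u)\Big[\frac{(1-u)\omega}\kappa\,\partial_u-\Big(1-\frac\eta2\Big)(1-\bar\theta u)+\frac{\eta\theta u}2\Big].$$
The operator $\mathcal K$ has polynomial coefficients and preserves multiples of $\omega$. So, as a formal series in $\varepsilon$, the inverse $y^{-1}$ sends polynomials in $u,\theta$ to multiples of $\varepsilon^2\omega$.

It follows that the equation
$$\mathcal B\Phi=0,\quad\Phi|_{u=0}=1,\qquad\text{where}\quad\mathcal B=\omega\partial_u+\varepsilon^{-1}\sum_{m\ge0}y^{-m-1}(e_m+be_{m+1}),\tag{15}$$
has a unique solution $\Phi\in\mathcal U[u,\theta][[\varepsilon]]$, obtained by iteration. Put $S=\Phi|_{u=1}$. Its constant term in $\mathcal U$ is $1$.

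Define $\iota(s)=\gamma_0+\gamma_1s$ by $\mu+\sigma s=\mu^-+\sigma^-\iota(s)$. With $\varrho=(1-\varepsilon^3\bar\theta^2)^{1/2}$ and $\varsigma=\theta\varrho+\bar\theta$, we have
$$\gamma_1=\frac{\varrho^{1/3}}{\varsigma^{4/3}},\qquad\gamma_0=\gamma_1\varepsilon\bar\theta\,\frac{1+\varsigma}{1+\varrho},\qquad\varepsilon^-=\varepsilon\Big(\frac\varsigma\varrho\Big)^{2/3},\qquad\tau^-=\frac{\tau\varrho}{\varsigma^2}.\tag{16}$$
These are analytic at $\varepsilon=0$, uniformly in $\theta\in[0,1]$. Composition with $\iota$ in each variable has the Taylor series
$$\mathcal T=\exp((\log\gamma_1)e_1)\exp(\gamma_0e_0)\in\mathcal U[[\varepsilon]].$$
Write $[\,\cdot\,]_K$ for truncation of a series below order $\varepsilon^K$.

**Proposition 9.** For every $K$, we have $F_n^-=[\mathcal T^{-1}S]_KF_n+O_w(\varepsilon^K)$.

*Proof.* Equation (10) says that $F^\bullet=F_n+\mathcal VF^\bullet$, where
$$\mathcal VX=\int_0^u\frac1{\varepsilon\omega}\sum_j(1+bs_j)\,\mathcal G_{s_j}\partial_{s_j}X\;du .$$
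Since $g(0)=0$, we have $\mathcal G_x(x-y)P=P$ for every polynomial $P(u)$. For $x\ge s_0-1$ and small $\varepsilon$, (14) gives
$$(x-y)(\varepsilon^2\bar\theta\omega)=1+\varepsilon^3\bar\theta^2\omega^{-1}\mathcal K\omega+\varepsilon^2\bar\theta\omega x\ge\tfrac12 .$$
The kernel of $\mathcal G_x$ is positive, so $\mathcal G_x1\le2\varepsilon^2\omega$.

This kernel is entire in $x$, and its modulus is a decreasing function of $\operatorname{Re}x$. By Cauchy's estimate, its $k$-th $x$-derivative at any $x\ge s_0$ is bounded by $k!$ times the kernel at $s_0-1$. Hence $\mathcal V$ maps $O_w(\varepsilon^k)$ to $O_w(\varepsilon^{k+1})$. Iterating,
$$F^t=\sum_{k<K}\mathcal V^kF_n+O_w(\varepsilon^K)\qquad\text{uniformly in }t.$$

To evaluate the iterates, let $\mathcal C=\varepsilon\bar\theta^2\mathcal K+\bar\theta\omega x$, which preserves multiples of $\omega$. For a polynomial $P$,
$$\mathcal G_xP=\sum_{l<K}(-\varepsilon^2\mathcal C)^l(\varepsilon^2\bar\theta\omega P)+\mathcal G_x\big[\omega^{-1}(-\varepsilon^2\mathcal C)^K\omega P\big].$$
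To check this, apply $x-y=(\varepsilon^2\bar\theta\omega)^{-1}(1+\varepsilon^2\mathcal C)$ and then $\mathcal G_x$ to the finite sum. The expression in brackets is $\varepsilon^{2K}$ times a polynomial in $u,x,\theta,\varepsilon$. The kernel bounds show that it contributes $O_w(\varepsilon^K)$.

Up to this error we may therefore replace $\mathcal G_x$ by the formal inverse $(x-y)^{-1}=-\sum_mx^my^{-m-1}$. The iteration then becomes the one that solves (15). Thus $F^t=[\Phi]_KF_n+O_w(\varepsilon^K)$.

As $t\to\infty$, $F^t$ tends to $F_n^-\circ\iota$ on $(-1/b,\infty)^d$. Compose with $\iota^{-1}$ and apply Taylor's theorem to the test function. ∎

## 6. The intertwining identity

This section is purely algebraic. Fix $\theta\in(0,1)$, regard $\varepsilon$ as an indeterminate, and define all parameters by (12) and (16). Let $D^-$ be the series $D$ evaluated at $h^-=(\varepsilon^-)^2/4$ and $\tau^-$.

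**Proposition 10.** $SD=\mathcal TD^-$ in $\mathcal U[[\varepsilon]]$.

We prove this by transporting the equations (5) from $u=0$ to $u=1$.

### 6.1 A commutation relation

We use the coordinate $\lambda=\mu+\sigma s$, and write $L[v]=L(\sigma^{-1}v(\mu+\sigma s))$. Relation (4) keeps its form, with residues taken at $\mu$. Over $\mathbb R((\varepsilon))$, the fields $v_k$ span
$$\mathfrak n=\{v=\lambda a(\lambda):\ a\text{ is a polynomial in }(\lambda-\mu)^{-1}\text{ without constant term}\}.$$
Equation (5) says that $L[v]D=\operatorname{Res}_\mu(vT)\,D$ for $v\in\mathfrak n$.

Let $\partial$ denote multiplication by $\kappa t$. By (13), $[\partial,z]=1$. By (14), $z-\mu$ is invertible on $\mathbb R(u)((\varepsilon))$. So this space carries an action of the algebra of differential operators in a variable $z$ whose coefficients are Laurent polynomials in $z-\mu$. We may verify identities in this algebra inside the larger algebra with rational coefficients.

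Put
$$\nabla=\partial+\frac\kappa2+\frac{\kappa(N-M-\eta)}{2z},\qquad H=\frac z\kappa\nabla^2+\nabla,\qquad\widetilde T(\lambda)=T(\lambda)+\frac\kappa{2\lambda}.$$
From (13) and (2),
$$-t(1+t)\partial_t=\kappa^{-1}z\partial^2+(z+N-M+\kappa^{-1})\partial+\kappa N=H-z\widetilde T(z).$$
Let $\psi(\lambda)=\lambda/(z-\lambda)$, expanded in powers of $(\lambda-\mu)/(z-\mu)$. The operator in (15) is then
$$\mathcal B=L[\psi]+z\widetilde T(z)-H.$$

For $v=\lambda a\in\mathfrak n$, define
$$\mathcal W(v)=L[v]-\operatorname{Res}_\mu(v\widetilde T)+v(z)\nabla+\Delta_*v'(z),\qquad\Delta_*=\frac{3\kappa}4-\frac12 .$$
The term $v(z)\nabla=a(z)\,z\nabla$ involves no inverse of $z$. We extend $\mathcal W$ linearly to fields whose coefficients are functions of $z$, placing those coefficients on the left.

**Lemma 11.** Put $\rho=a(z)+2za'(z)$ and
$$\tilde v=v\psi'-v'\psi+v(z)\,\partial_z\psi+\rho\,\psi .$$
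Then $\tilde v$ is a combination of elements of $\mathfrak n$ with coefficients polynomial in $(z-\mu)^{-1}$, and
$$[\mathcal W(v),\mathcal B]+\rho\,\mathcal B=\mathcal W(\tilde v).\tag{17}$$

*Proof.* We have $\tilde v=\lambda\tilde a$, where
$$\tilde a(\lambda)=\frac{z\,(a(\lambda)-a(z))}{(z-\lambda)^2}+\frac{\rho-v'(\lambda)}{z-\lambda}.$$
The choice of $\rho$ removes the pole at $\lambda=z$, and $\tilde a$ vanishes at infinity. So $\tilde a$ equals its principal part at $\mu$. This proves the first claim.

In the following formulas, $a$, $v$ and their derivatives on the right sides are evaluated at $z$. Expansion at $\lambda=z$, $0$ and $\infty$ gives
$$\tilde v(z)=\tfrac32zv''-za',\qquad\partial_\lambda\tilde v(z)=v''+\tfrac23zv''',$$
$$\tilde a(0)=2a',\qquad\tilde a(\lambda)=-\frac\rho\lambda-\frac{v+z\rho}{\lambda^2}+O(\lambda^{-3}).$$
We compare the three kinds of terms in (17).

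*Terms containing $L$.* These agree by the definition of $\tilde v$. The bracket $[L[v],L[\psi]]$ also contributes the central term
$$-\frac c{12}\operatorname{Res}_\mu(v'''\psi)=-\frac c{12}\,zv''',$$
as one sees by moving the residue to $\lambda=z$.

*Terms containing $\widetilde T$.* Write $\widetilde T=T_0+T_1/\lambda+T_2/\lambda^2$. Moving the residue to $0$ and $\infty$ gives
$$-\operatorname{Res}_\mu(\tilde v\widetilde T)=2a'T_2+\rho T_1+(v+z\rho)T_0=v\,(z\widetilde T)'+\rho\,z\widetilde T .$$
This is the corresponding term on the left side of (17).

*Remaining terms.* Since $z\rho=2zv'-v$, the coefficient of $\nabla^2$ cancels in
$$[H,\,v\nabla+\Delta_*v']-\rho H=\Big(\frac{1+2\Delta_*}\kappa\,zv''-za'\Big)\nabla+\Delta_*v''+\frac{\Delta_*}\kappa\,zv'''.$$
Add the central term. The result equals $\tilde v(z)\nabla+\Delta_*\partial_\lambda\tilde v(z)$, because
$$\frac{1+2\Delta_*}\kappa=\frac32,\qquad\frac{\Delta_*}\kappa-\frac c{12}=\frac23\Delta_* .\qquad∎$$

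We also need the size of $\tilde v$. In the coordinate $s$, the field $\psi$ is $\varepsilon^{-1}(1+bs)/(y-s)$. So $\tilde v_k/(1+bs)$ is the principal part at $s=0$ of
$$\varepsilon^{-1}(1+bs)\big(s^{-k}(y-s)^{-2}+ks^{-k-1}(y-s)^{-1}\big).$$
Therefore
$$\tilde v_k=\varepsilon^{-1}y^{-1}\sum_{l=1}^{k+1}c_{kl}\,v_l,\qquad c_{kl}\in\mathbb Z[b,y^{-1}].\tag{18}$$

### 6.2 The endpoints

Let $\mathcal A$ be the ring of rational functions of $u$ with no pole in $[0,1]$, and let $\mathcal M=(\mathcal U\otimes\mathcal A)((\varepsilon))$. Let $\mathrm{ev}_0$ and $\mathrm{ev}_1$ denote evaluation at $u=0$ and $u=1$.

By (14), $J=(z-\mu)^{-1}$ maps $\mathcal M$ into $\omega\mathcal M$. Written in the variable $u$, every term of $z$ in (13) has a factor $1-u$. Also
$$z\partial=-u(1-u)\partial_u-\kappa N+\frac{\kappa M\theta u}{1-\bar\theta u}.$$
So $\mathcal W(v)$ preserves $\mathcal M$, and
$$\mathrm{ev}_0J=0,\qquad\mathrm{ev}_1J=-\mu^{-1}\mathrm{ev}_1,\qquad\mathrm{ev}_1\,z\partial=\kappa(M-N)\,\mathrm{ev}_1 .$$
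Thus a polynomial in $J$ is evaluated at $z=\infty$ when $u=0$, and at $z=0$ when $u=1$.

At $u=0$, the only surviving part of $v(z)\nabla+\Delta_*v'(z)$ is $\frac\kappa2v(\infty)=\frac\kappa2\operatorname{Res}_\mu a$. At $u=1$ the same operator contributes
$$a(0)\Big(\kappa(M-N)+\frac\kappa2(N-M-\eta)+\Delta_*\Big)=\frac\kappa4\big(2(M-N)+1\big)\,a(0).$$
Now $a(0)=-\operatorname{Res}_\mu(a/\lambda)$, and (2) gives
$$T^-=\widetilde T+\frac{\kappa\,(2(M-N)+1)}{4\lambda^2}.$$
We conclude that
$$\begin{aligned}\mathrm{ev}_0\,\mathcal W(v)&=\big(L[v]-\operatorname{Res}_\mu(vT)\big)\,\mathrm{ev}_0,\\ \mathrm{ev}_1\,\mathcal W(v)&=\big(L[v]-\operatorname{Res}_\mu(vT^-)\big)\,\mathrm{ev}_1 .\end{aligned}\tag{19}$$

### 6.3 Proof of Proposition 10

Put $E_k=\mathcal W(v_k)(\Phi D)\in\mathcal M$. By (5) and (19), $E_k$ vanishes at $u=0$. Since $\mathcal B(\Phi D)=0$, equations (17) and (18) give
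$$\omega\,\partial_uE_k=-L[\psi]E_k-\varepsilon^{-1}y^{-1}\sum_lc_{kl}E_l .\tag{20}$$
The $\varepsilon$-orders of the $E_k$ are bounded below uniformly in $k$. Indeed, $k$ enters $\mathcal W(v_k)$ only through $L(v_k)$, integer factors, and nonnegative powers of $y^{-1}$ and $b$.

Suppose some $E_k$ is nonzero, and let $j$ be the least order that occurs. The right side of (20) is $\omega$ times an element of order at least $j+1$. So the coefficient of $\varepsilon^j$ in each $E_k$ is constant in $u$. It vanishes at $u=0$, which is a contradiction.

Hence all $E_k$ vanish. Evaluating at $u=1$ gives
$$L[v]\,SD=\operatorname{Res}_\mu(vT^-)\,SD\qquad(v\in\mathfrak n).\tag{21}$$

It remains to change coordinates. By (4), $\mathcal TL(v)\mathcal T^{-1}=L(\gamma_1^{-1}v\circ\iota)$, expanded in powers of $\varepsilon$. Let $v_k^-=(1+b^-s)s^{-k}$. Since $1+b^-\iota(s)=(\mu/\mu^-)(1+bs)$, the field $\gamma_1^{-1}v_k^-\circ\iota$ is an $\varepsilon$-adically convergent combination of the $v_l$. So (21) applies to it.

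We have $\sigma^2T^-(\mu+\sigma s)=\gamma_1^2Q^-(\iota(s))$. The eigenvalue in (21) is therefore
$$\operatorname{Res}_0\big(\gamma_1\,(v_k^-Q^-)\circ\iota\big)=\operatorname{Res}_0(v_k^-Q^-).$$
Thus $\mathcal T^{-1}SD$ satisfies (5) with the lower parameters, and its constant term is $1$. By the uniqueness in Proposition 4, it equals $D^-$. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Proposition 4 gives the algebraic assertions and part (c). Lemma 8 gives the smoothness of $F_\infty$.

**Step 1: the expansion in the weak sense.** Fix $K>3$. For the ensemble $(n,p)$, put $Z_{n,p}=[D^{-1}]_KF_n$. Proposition 10 gives $(D^-)^{-1}\mathcal T^{-1}S=D^{-1}$. Together with Proposition 9 and the uniform analyticity in (16), this yields
$$Z^-_{n,p}-Z_{n,p}=O_w(\varepsilon^K)$$
in both Cases I and II.

Sum these estimates along the chain
$$(n,p),\ (n,p+1),\ (n+1,p+1),\ (n+1,p+2),\ \dots$$
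Each member is the lower ensemble of the next. By Lemmas 7 and 8, $Z$ tends to $F_\infty$ in the sense of distributions along the chain. Since $\sum_{k\ge0}(n+k)^{-K/3}=O(\varepsilon^{K-3})$, we obtain
$$[D^{-1}]_KF_n=F_\infty+O_w(\varepsilon^{K-3}).$$
Apply $[D]_K$ and take $K=2m+5$. This gives
$$R_m=O_w(h^{m+1})\qquad\text{for every }m.\tag{22}$$

**Step 2: pointwise bounds.** By Lemma 8, each derivative of $R_m$ is uniformly bounded on a neighbourhood of the set considered in (a) or (b). Let $r$ be the norm index in (22), and put $r'=r+|\alpha|+d$. Mollify $\partial^\alpha R_m$ at scale $\delta$, using a test function of integral one whose moments of orders $1,\dots,r'-1$ vanish. Taylor's theorem and (22) give
$$|\partial^\alpha R_m(s)|\le Ch^{m+1}\delta^{-r'}(1+|s|)^r+C\delta^{r'}.$$
Choosing $\delta^{r'}=h^{(m+1)/2}$ yields
$$|\partial^\alpha R_m(s)|\le Ch^{(m+1)/2}(1+|s|)^r.$$
If $d=1$, Lemma 8 also gives $|\partial^\alpha R_m(s)|\le Ce^{-3As}$, because the $D_j$ have no constant term. The geometric mean of these two bounds is $O(h^{(m+1)/4}e^{-As})$.

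Now use these estimates with $4m+3$ in place of $m$, and write
$$R_m=R_{4m+3}+\sum_{j=m+1}^{4m+3}h^jD_jF_\infty .$$
Lemma 8 bounds the last sum. This proves (a) and (b) for $p<\infty$.

**Step 3: the Gaussian case.** Fix $n$ and let $p\to\infty$. From the density, the vector $((\lambda_i-p)/\sqrt p)_i$ converges in law to the Gaussian ensemble. So $(x_i)$, $h$ and $\tau$ converge to their Gaussian counterparts, and $F_n$ converges pointwise. By Lemma 8 and the Arzelà–Ascoli theorem, its derivatives converge too. The bounds are uniform in $p$, so they pass to the limit. ∎

### Proof of Corollary 2

Dieng's theorem [8, Theorem 2.1], after taking square roots, identifies $F_\infty$ for $f(j)=(1-\xi)^j$ with the right sides in Corollary 2 at $h=0$.

The Painlevé equation gives $\int_s^\infty q^2\,dx=q'^2-sq^2-q^4$. Hence
$$\partial_sF_\pm=\tfrac12\big(q'^2-sq^2-q^4\pm q\big)F_\pm .$$
The ring $\mathbb Q[s,\tau,q,q']$ is closed under $\partial_s$, and this derivation commutes with $(q,q')\mapsto(-q,-q')$. So for $\beta=1$ there are rational polynomials $\Pi_j$ with
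$$D_jF_\pm=\Pi_j(s,\tau,\pm q,\pm q')\,F_\pm .$$
Theorem 1(b) gives the first formula. By Theorem 1(c), the series $D$ for $\beta=4$ is the series for $\beta=1$ in the variable $2^{2/3}s$ and the parameter $2^{-2/3}h$. This gives the second formula. ∎
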